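\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\HH}{\mathbb H}
\newcommand{\ve}{\varepsilon}
\newcommand{\ol}{\overline}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title[Critical angles for blow-up of the vorticity]
{The critical angles for blow-up of the vorticity in two-dimensional Euler flows on domains with corners}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine which corners of a planar domain can make the vorticity of an ideal fluid singular. On every bounded convex domain, continuous vorticity stays continuous up to the boundary for all time. At every corner of angle $\theta>\pi$, some smooth compactly supported vorticity becomes discontinuous in finite time; no symmetry is needed. If $\theta\ge 3\pi/2$, as in an L-shaped domain, there is a stable blow-up, which survives all small bounded perturbations of the initial vorticity and all small bounded forces. In a polygon with all angles less than $3\pi/2$, every blow-up from smooth compactly supported data can be prevented by an arbitrarily small force that is smooth in space. Hence $\pi$ is the threshold for the existence of singularities and $3\pi/2$ is the threshold for their stability.
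\end{abstract}

\maketitle

\section{Introduction}

Let $\Omega\subset\R^2$ be a bounded Jordan domain. The vorticity $\omega$ of an ideal fluid confined to $\Omega$ satisfies
\begin{equation}\label{eq:Euler}
\partial_t\omega+u\cdot\nabla\omega=F,\qquad \omega(\cdot,0)=\omega_0,
\end{equation}
where
\begin{equation}\label{eq:BS}
u=(\partial_2\psi,-\partial_1\psi),\qquad -\Delta\psi=\omega,\qquad \psi\in H^1_0(\Omega).
\end{equation}
The term $F$ is the curl of a body force. It serves only to test stability, and \emph{$F=0$ unless we say otherwise}. A \emph{solution} is a bounded distributional solution of \eqref{eq:Euler}--\eqref{eq:BS} that is weak-$*$ continuous in time.

If $\partial\Omega$ is smooth, then smooth vorticity stays smooth \cite{W,H} and its gradient grows at most double exponentially. Kiselev and \v Sver\'ak \cite{KS} attained this rate at a hyperbolic stagnation point on the boundary of a disk; see \cite{CZ} for the situation without boundary. On nonsmooth domains global solutions still exist \cite{GL}, and they are unique if the only singular boundary points are finitely many corners of angle at most $\pi/2$ \cite{LMW}. Kiselev and Zlato\v s \cite{KZ} showed that on a symmetric domain with cusps the vorticity can lose continuity in finite time.

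Itoh, Miura and Yoneda \cite{IMY} asked how growth and loss of continuity depend on the angle $\theta$ of a corner. They proved that continuity persists for $\theta\le\pi/2$ and proposed $\pi/2$ as the threshold, because beyond this angle boundary particles can reach the vertex in finite time. They also treated odd data in symmetric domains with $\theta>\pi$. Lacave and Zlato\v s \cite{LZ} proved that interior particles never reach the boundary if all angles are less than $\pi$, and gave symmetric examples with a reentrant corner in which they do. Han and Zlato\v s \cite{HZ} extended the first statement to a class containing all convex domains. Vorticity of one sign does not reach the boundary even at reentrant corners \cite{L,HZ2}. For uniqueness with vorticity that is not constant near a rough boundary see \cite{AN1,AN2}, and for H\"older and Sobolev regularity in domains with corners see \cite{Ch,So}.

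To our knowledge, the examples in which an interior particle reaches a corner all rely on a reflection symmetry, which holds a stagnation point at the vertex. They do not tell us whether every reentrant corner produces singularities, or whether any such singularity survives a perturbation. We answer both questions, and we settle the question of continuity on convex domains.

\begin{defn}\label{defn:corner}
(i) A point $p\in\partial\Omega$ is a \emph{corner of angle} $\theta\in(0,2\pi)$ if $\Omega$ coincides near $p$ with a sector of vertex $p$ and opening $\theta$. It is convenient to allow $\theta=\pi$. The corner is \emph{reentrant} if $\theta>\pi$.

(ii) A solution \emph{blows up at $p$ at time $T$} if the essential oscillation of $\omega(\cdot,T)$ on $\Omega\cap B(p,r)$ does not tend to zero as $r\to0$.

(iii) A function $\omega^\sharp\in C_c^\infty(\Omega)$ has a \emph{stable blow-up} at $p$ if there are $\ve,T_0>0$ such that, whenever $\|\omega_0-\omega^\sharp\|_\infty+\|F\|_\infty\le\ve$, every solution on $[0,T_0]$ blows up at $p$ at some time $T\in(0,T_0)$.
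\end{defn}

We begin with convex domains. Here the velocity need not satisfy any Osgood condition at the boundary, and its trajectories in $\ol\Omega$ need not be unique.

\begin{thm}\label{thm:convex}
Let $\Omega$ be a bounded convex domain and let $\omega$ be any solution. Then the flow of $u$ extends to a continuous family of homeomorphisms of $\ol\Omega$. If $\omega_0\in C(\ol\Omega)$, then $\omega\in C(\ol\Omega\times[0,\infty))$.

If, in addition, $\omega_0$ is Lipschitz and every tangent cone of $\Omega$ has opening greater than $\pi/2$, then there are $c,C>0$, depending only on $\Omega$, such that
\begin{equation}\label{eq:holder}
|\omega(z,t)-\omega(p,t)|\le C\|\omega_0\|_{\rm Lip}\,|z-p|^{c\exp(-C\|\omega_0\|_\infty t)}
\quad\text{for } z\in\ol\Omega,\ p\in\partial\Omega .
\end{equation}
\end{thm}

\begin{rem}
The loss of continuity stated in \cite{IMY} for $\pi/2<\theta<\pi$ is obtained by comparing a boundary particle arriving at the vertex with a particle resting there. Theorem \ref{thm:convex} shows that, in a convex domain, this is only an ambiguity in the value assigned at the vertex. The resting trajectory is not a limit of interior trajectories, and the solution has a continuous representative.
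\end{rem}

Next we turn to reentrant corners. Nothing is assumed about the rest of the boundary.

\begin{thm}\label{thm:blowup}
Suppose that $\Omega$ has a corner $p$ of angle $\theta\in(\pi,2\pi)$. For every $n>0$ there are $\omega_0\in C_c^\infty(\Omega)$ and $T>0$ such that the solution is unique, smooth and compactly supported for $0\le t<T$, blows up at $p$ at time $T$, and satisfies
\[
\|\nabla\omega(t)\|_\infty\ge\exp\big((T-t)^{-n}\big)\quad\text{for $t<T$ close to $T$.}
\]
\end{thm}

Our last result identifies a second critical angle.

\begin{thm}\label{thm:stable}
(a) Suppose that $\Omega$ has a corner $p$ of angle $\theta\in[3\pi/2,2\pi)$. Then some $\omega^\sharp\in C_c^\infty(\Omega)$ has a stable blow-up at $p$. If $F=0$ and the perturbed datum $\omega_0$ is smooth and supported in a small neighborhood of $\supp\omega^\sharp$, then the solution is unique and smooth until the blow-up time $T$, and
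\begin{equation}\label{eq:rate}
\|\nabla\omega(t)\|_\infty\ge
\begin{cases}
c\exp\big(c\,(T-t)^{-(2\theta-3\pi)/\pi}\big)&\text{if }\theta>3\pi/2,\\
c\,(T-t)^{-n}&\text{if }\theta=3\pi/2.
\end{cases}
\end{equation}
Here $n$ may be prescribed before $\omega^\sharp$ is chosen.

(b) Let $\Omega$ be a polygon with all angles less than $3\pi/2$. There are $\varphi_1,\dots,\varphi_J\in C_c^\infty(\Omega)$, one for each reentrant corner, with the following property. For all $\omega_0\in C_c^\infty(\Omega)$ and $\ve>0$ there are piecewise constant functions $h_j$ with $|h_j(t)|\le\ve e^{-t}$ such that the solution with $F=\sum_jh_j(t)\varphi_j$ is unique and belongs to $C_c^\infty(\Omega)$ at every time $t\ge0$.
\end{thm}

\begin{cor}
A polygon preserves the continuity of every continuous initial vorticity if and only if it is convex. It admits a stable blow-up if and only if one of its angles is at least $3\pi/2$.
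\end{cor}

\begin{rem}
No force is used to produce the singularities in Theorems \ref{thm:blowup} and \ref{thm:stable}(a), but one is used to remove them in Theorem \ref{thm:stable}(b). For the unforced equation and $\pi<\theta<3\pi/2$, our proof shows that an interior particle can reach the corner only when two scalar functionals of the vorticity, $a$ and $q$ below, vanish simultaneously. We do not prove that a perturbation of the initial datum alone always avoids this.
\end{rem}

We now explain where $3\pi/2$ comes from. As in \cite{LMW,IMY} we use a conformal coordinate $w=x+iy$ in the upper half-plane, with the corner at $0$. Near a reentrant corner the particles move, to leading order, by
\[
\dot x=|w|^{-\gamma}\big(a(t)+b(t)x\big),\qquad \dot y=-|w|^{-\gamma}b(t)y,\qquad \gamma=\frac{2\theta}{\pi}-2 .
\]
When $a$ changes sign, the stagnation point $x=-a/b$ runs through the corner. If $b>0$, it draws fluid toward the wall at the rate $b|a/b|^{-\gamma}$. At a simple zero of $a$, which is a stable event, this rate fails to be integrable in time exactly when $\gamma\ge1$, that is, when $\theta\ge3\pi/2$. For smaller angles we need a zero of order $m$ with $m\gamma>1$. The difficulty is then that $a$ depends on the collapsing vorticity itself, so its zero has to be tuned to order $m$ at the blow-up time. We show that the vorticity near the corner has so little mass that $a$ is almost analytic in time, and we use a shooting argument. On convex domains, we instead measure position along the boundary by the amount of fluid next to it. In this coordinate the motion near the boundary is log-Lipschitz up to small errors. Related changes of variables appear in the uniqueness proofs of Agrawal and Nahmod \cite{AN1,AN2}.

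We identify $\R^2$ with $\C$. The letter $M$ denotes a bound for $\|\omega\|_\infty$ and $\|F\|_\infty$. Constants $c,C>0$ may depend on $\Omega$, $M$ and the boundary point under discussion. We write $X\lesssim Y$ for $X\le CY$, and $X\approx Y$ if also $Y\lesssim X$.

\section{Preliminaries}

We use three standard facts about solutions.

\smallskip
\noindent(S1) Since $u\in L^2$, equation \eqref{eq:Euler} can be tested with any function in $H_0^1(\Omega)$. Thus $t\mapsto\omega(t)$ is Lipschitz in $H^{-1}(\Omega)$, with a constant depending only on $\Omega$ and $M$. On $\{\|\omega\|_\infty\le M\}$ the $H^{-1}$ topology is the weak-$*$ topology, which is compact. Consequently every weak-$*$ continuous functional of $\omega$ has a modulus of continuity in time that is independent of the solution.

\smallskip
\noindent(S2) On compact subsets of $\Omega$ the velocity is bounded, log-Lipschitz and in $W^{1,2}$, uniformly in time. Trajectories are therefore unique, depend continuously on their starting points and preserve area as long as they stay in $\Omega$. Along almost every such trajectory the change of $\omega$ between two given times is the integral of $F$; see \cite{DL,HZ}. A \emph{trajectory} always means one lying in the open set $\Omega$.

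\smallskip
\noindent(S3) Let $\omega_0\in C_c^\infty(\Omega)$, and let $F$ be zero or as in Theorem \ref{thm:stable}(b). In the interior, the Green function is the planar one plus a smooth function, so the classical theory \cite{MB,MP} applies; see also \cite{L,LZ}. The solution is unique, smooth in space and compactly supported, and it depends continuously on the datum, until some trajectory issuing from $\supp\omega_0$ or $\supp F$ approaches $\partial\Omega$.

\smallskip
Fix $p\in\partial\Omega$ and a conformal map $g$ of the upper half-plane $\HH$ onto $\Omega$ with $g(0)=p$. We regard $\omega$ and $\psi$ as functions of $w=x+iy\in\HH$, write $\zeta=\xi+i\eta$ for the variable of integration, and put
\[
\rho=|g'|^2,\qquad d\mu=\omega\rho\,d\xi\,d\eta .
\]
Then $\int_\HH\rho=|\Omega|$ and $\psi(w)=\frac1{2\pi}\int\log\frac{|w-\bar\zeta|}{|w-\zeta|}\,d\mu$. Hence $V=\psi_y+i\psi_x$ belongs to $L^2(\HH)$ and
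\begin{equation}\label{eq:V}
V(w)=\frac1\pi\int\frac{\eta\,d\mu}{(w-\zeta)(w-\bar\zeta)},\qquad
B(w):=\frac{\im V(w)}{y}=\frac2\pi\int\frac{(\xi-x)\eta\,d\mu}{|w-\zeta|^2|w-\bar\zeta|^2}.
\end{equation}
Trajectories satisfy $\rho\dot w=\ol V$, that is,
\begin{equation}\label{eq:ode}
\rho\,\dot x=\re V,\qquad \rho\,\dot y=-yB .
\end{equation}
Since $\eta\le|w-\bar\zeta|$, we have
\begin{equation}\label{eq:crude}
|V(w)|\lesssim\int_\HH\frac{\rho(\zeta)\,d\xi\,d\eta}{|w-\zeta|},\qquad
|B(w)|\lesssim\int_\HH\frac{\rho(\zeta)\,d\xi\,d\eta}{|w-\zeta||w-\bar\zeta|}.
\end{equation}

We call $p$ a \emph{convex point} if $\Omega$ is convex or $p$ is a corner of angle at most $\pi$. In all cases $\theta$ denotes the opening of the tangent cone at $p$, and $\gamma=2\theta/\pi-2$.

\begin{lem}\label{lem:rho}
(a) If $p$ is a corner, then after a dilation of $w$ we have $\rho=|w|^\gamma\rho_1$ near $0$, where $\rho_1$ is real analytic in a full neighborhood of $0$, even in $y$, and $\rho_1(0)=1$.

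(b) If $p$ is a convex point, then near $0$
\begin{equation}\label{eq:SC}
\rho(w)=\exp\Big(H(w)-\int\log|w-s|\,d\nu(s)\Big).
\end{equation}
Here $H$ is smooth up to the real axis, and $\nu\ge0$ is a measure on a real interval with $\nu(\{0\})=-\gamma$ and total mass $k<2$. If $\theta>\pi/2$, we may take $k<1$. Near $0$ we have $1\lesssim\rho\lesssim y^{-k}$ and
\begin{gather}
\rho(w')\lesssim\rho(w)\lesssim(y'/y)^k\rho(w')\qquad\text{if }|w-w'|\lesssim y'=\im w',\label{eq:P1}\\
\int_{B(x,R)\cap\HH}\rho\lesssim R^2\rho(x+iR).\label{eq:P2}
\end{gather}
\end{lem}

\begin{proof}
(a) After a rigid motion of $\Omega$, the map $g^{\pi/\theta}$ is real on the real axis near $0$. It extends by Schwarz reflection, with positive derivative at $0$. Thus $g'=w^{\gamma/2}G$, where $G$ is holomorphic, real on the real axis, and $G(0)>0$. A dilation gives $G(0)=1$, and $\rho_1=G(x+iy)G(x-iy)$.

(b) At a corner, \eqref{eq:SC} follows from (a). A conformal map $f$ of the unit disk onto a convex domain satisfies
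$|f'(z)|=|f'(0)|\exp\big(-\frac1\pi\int\log|z-s|\,d\beta(s)\big)$, where $\beta\ge0$ measures the turning of the boundary and has an atom $\pi-\theta$ at a point of opening $\theta$; see \cite[Chapter 3]{P}. Compose $f$ with a M\"obius map and absorb into $H$ the part of $\beta$ outside a short arc around $f^{-1}(p)$. This gives \eqref{eq:SC} with $k$ as close to $-\gamma$ as we wish.

If $|w-w'|\lesssim y'$ and $s\in\R$, then $|w-s|\lesssim|w'-s|\lesssim(y'/y)|w-s|$. This proves \eqref{eq:P1}, and hence $1\lesssim\rho\lesssim y^{-k}$. For \eqref{eq:P2} we may assume $k>0$. By Jensen's inequality,
\[
\frac{\rho(\zeta)}{\rho(x+iR)}\lesssim\int\Big(\frac{|x+iR-s|}{|\zeta-s|}\Big)^k\,\frac{d\nu(s)}k .
\]
As $k<2$, the mean of the integrand over $\zeta\in B(x,R)$ is bounded uniformly in $s$.
\end{proof}

From now on $r_0>0$ is a small radius such that Lemma \ref{lem:rho} holds for $|w|\le100r_0$.

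\section{The key lemmas}

We first describe the flow near a convex point. Part (a) of the next lemma is a local form of the estimates in \cite{LZ,HZ}; the new point is (c).

\begin{lem}\label{lem:convex}
Let $p$ be a convex point, and consider trajectories in $\{|w|\le r_0\}$.

(a) We have $|\dot w|\lesssim1$ and $|\dot y|\lesssim y\log(1/y)$. In particular, no trajectory accumulates at $p$ in finite time.

(b) If $\theta\le\pi/2$, then $|\dot w|\lesssim|w|\log(1/|w|)$.

(c) If $\theta>\pi/2$, there are $\tau,c>0$ such that the following holds. If two trajectories satisfy $|w_1|,|w_2|\le r_0/2$ and $y_1+y_2+|x_1-x_2|\le d$ at time $s$, then $y_1+y_2+|x_1-x_2|\lesssim d^c$ for $|t-s|\le\tau$.
\end{lem}

\begin{proof}
Split the integrals in \eqref{eq:crude} into the disk $|\zeta-w|<y/2$, where $\rho\approx\rho(w)$, dyadic annuli around $w$, and the region $|\zeta-w|>2r_0$. By \eqref{eq:P2},
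\begin{equation}\label{eq:sums}
|V(w)|\lesssim1+\sum_RR\,\rho(x+iR),\qquad |B(w)|\lesssim1+\sum_R\rho(x+iR),
\end{equation}
where $R$ runs over $y,2y,4y,\dots$ up to $4r_0$. Since $1\lesssim\rho(x+iR)\lesssim\rho(w)$, part (a) follows. If $\theta\le\pi/2$, then $\nu(\{0\})\ge1$, so \eqref{eq:SC} gives $\rho(x+iR)\lesssim\rho(w)|w|/R$ and $1\lesssim\rho(w)|w|$. This proves (b).

For (c) we have $k<1$, and we may assume that $d$ is small. Put $\ve=d^{1/2}$. If $\tau$ is small, then by (a) both trajectories stay in $\{|w|\le r_0,\ y\le\ve\}$. Let $r=|x_1-x_2|+\ve$. The region $|\zeta-x_1|<4r$ contributes to $V(w_j)$ at most
\[
C\sum_{y_j\le R\le8r}R\,\rho(x_j+iR)\lesssim r\rho(x_1+ir),
\]
by \eqref{eq:P1} and $k<1$. Outside this region the kernels of $V(w_1)$ and $V(w_2)$ differ by $O(r|\zeta-x_1|^{-2})$. Therefore
\begin{equation}\label{eq:Vmod}
|V(w_1)-V(w_2)|\lesssim r\rho(x_1+ir)\log(1/\ve).
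\end{equation}

Now define $\Xi(x+iy)=\int_0^x\rho(x'+iy)\,dx'$. By \eqref{eq:SC},
\[
|\partial_y\rho|\lesssim y^{-k}\Big(1+\int\frac{y\,d\nu(s')}{(x-s')^2+y^2}\Big),\qquad\text{so}\qquad|\partial_y\Xi|\lesssim y^{-k}.
\]
Together with \eqref{eq:ode} and (a), this gives
\begin{equation}\label{eq:Xi}
\frac d{dt}\Xi(w_j)=\re V(w_j)+O\big(\ve^{1-k}\log(1/\ve)\big).
\end{equation}
Let $D=|\Xi(w_1)-\Xi(w_2)|+\ve^{1-k}$. We claim that $r\rho(x_1+ir)\lesssim D$. If $|x_1-x_2|\le\ve$, the left side is $O(\ve^{1-k})$. Otherwise \eqref{eq:P1} bounds it by $C|\Xi(x_1+i\ve)-\Xi(x_2+i\ve)|$, and $|\Xi(x_j+i\ve)-\Xi(w_j)|\lesssim\ve^{1-k}$. This proves the claim.

By \eqref{eq:Vmod} and \eqref{eq:Xi} we obtain $|\dot D|\le CD\log(1/\ve)$. Since $D(s)\lesssim\ve^{1-k}$ and $\rho\gtrsim1$, we conclude that $r\lesssim D\lesssim\ve^{1-k-C\tau}$. It remains to choose $C\tau<(1-k)/2$.
\end{proof}

In the rest of this section $p$ is a reentrant corner, so $0<\gamma<2$. Put $\kappa=\frac12\min(\gamma,1)$ and $P(\zeta)=\eta/(\pi|\zeta|^2)$, and define
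\[
a=a[\omega]=\int P\,d\mu,\qquad b=b[\omega]=\frac2\pi\int\frac{\xi\eta}{|\zeta|^4}\,d\mu .
\]
Both kernels are integrable against $\rho$, so $a$ and $b$ are weak-$*$ continuous linear functionals. We write $a(t)=a[\omega(t)]$, and similarly for other functionals.

\begin{lem}\label{lem:expansion}
For $|w|\le r_0$,
\begin{equation}\label{eq:expansion}
|V(w)-a-bw|\lesssim|w|^{1+\kappa},\qquad |B(w)-b|\lesssim|w|^\kappa+|w|^\gamma\log(|w|/y).
\end{equation}
In particular, $|w|^{1+\gamma}$ is uniformly Lipschitz in time along trajectories in $\{|w|\le r_0\}$.
\end{lem}

\begin{proof}
On $|\zeta|\ge2|w|$ we expand the kernels in \eqref{eq:V} at $w=0$. The remainders are $O(|w|^2|\zeta|^{-3})$ and $O(|w||\zeta|^{-3})$, and $\int_{|\zeta|\ge2|w|}\rho|\zeta|^{-3}\lesssim|w|^{\kappa-1}$. On $|\zeta|<2|w|$ we have $\rho\lesssim|w|^\gamma$. This region contributes $O(|w|^{1+\gamma})$ to $V$ and $a$, and $O(|w|^\gamma)$ to $b$. By \eqref{eq:crude} it contributes $O\big(|w|^\gamma(1+\log(|w|/y))\big)$ to $B$. The last assertion follows from \eqref{eq:ode}, since $V$ is bounded near $0$.
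\end{proof}

Formally $a'(t)=\int\omega\,\ol V\cdot\nabla P\,d\xi\,d\eta$, with $\ol V$ viewed as a vector. This integral may diverge at $0$, so we introduce
\[
q[\omega]=\int_\HH\omega\,\big(\ol V-a\mathbf 1_{\{|\zeta|<1\}}\big)\cdot\nabla P\,d\xi\,d\eta .
\]

\begin{lem}\label{lem:a}
The functional $q$ is weak-$*$ continuous on bounded subsets of $L^\infty$. For every solution with bounded $F$, and $\sigma=|t-s|$ small,
\begin{equation}\label{eq:aevol}
a(t)-a(s)=\int_s^t\big(q+a[F]\big)\,dt'+O\big(\sigma^{1+\kappa}+\sigma^{1/2}|a(s)|\big).
\end{equation}
\end{lem}

\begin{proof}
We have $|\nabla P|\lesssim|\zeta|^{-2}$. By \eqref{eq:expansion}, the factor multiplying $\omega$ in $q$ is $O(|\zeta|^{-1})$ near $0$. Away from $0$ we have $\nabla P\in L^2$, and weak-$*$ convergence of $\omega$ implies convergence of $V$ in $L^2$. So this factor converges in $L^1(\HH)$, and $q$ is continuous.

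Let $\chi$ be a radial cutoff that vanishes for $|\zeta|\le\sigma$ and equals $1$ for $|\zeta|\ge2\sigma$, with $|\nabla\chi|\lesssim1/\sigma$. The function $\chi P$ corresponds to an element of $H_0^1(\Omega)$, and $|a-\int\chi P\,d\mu|\lesssim\sigma^{1+\gamma}$. By (S1) and \eqref{eq:expansion},
\[
\frac d{dt}\int\chi P\,d\mu=q+a[F]+O\big(\sigma+|a|\log(1/\sigma)\big).
\]
Integrating first shows that $\sup|a|\lesssim|a(s)|+\sigma$ between $s$ and $t$. Inserting this bound and integrating again gives \eqref{eq:aevol}.
\end{proof}

The next two lemmas decide whether particles reach the corner.

\begin{lem}\label{lem:miss}
Suppose that a trajectory stays in $\{|w|\le r_0\}$ for $t<t_0$ close to $t_0$. Then either it converges to a point of $\HH$ as $t\to t_0$, or $w(t)\to0$. The second alternative is impossible in each of the following cases:
\begin{enumerate}
\item[(i)] $a(t_0)\neq0$;
\item[(ii)] $\gamma<1$ and $|a(t)|$ is comparable to $t_0-t$ for $t<t_0$ close to $t_0$.
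\end{enumerate}
\end{lem}

\begin{proof}
By \eqref{eq:ode} and \eqref{eq:expansion}, $L=\log(1/y)$ satisfies $|\dot L|\lesssim|w|^{-\gamma}+L$, and $|\dot w|\lesssim|w|^{-\gamma}$. So the trajectory converges in $\HH$ if $S=\int^{t_0}|w|^{-\gamma}dt$ is finite. If $S=\infty$, then $\liminf|w|=0$, and $w\to0$ because $|w|^{1+\gamma}$ is Lipschitz. It therefore suffices to show that, in both cases, $w\to0$ would imply $S<\infty$.

In case (i), $\dot x$ eventually has a fixed sign and $|\dot x|\gtrsim|w|^{-\gamma}$. Hence $S<\infty$.

In case (ii), write $\sigma=t_0-t$ and let $R(\sigma)$ be the supremum of $|w|$ on $[t_0-\sigma,t_0)$. Since $|V|\lesssim\sigma+|w|$, we have $R^{1+\gamma}\lesssim\sigma(\sigma+R)$. As $\gamma<1$, this forces $R\le\sigma$ for small $\sigma$, and then
\[
|w|\lesssim\sigma^{2/(1+\gamma)}=o(\sigma).
\]
Thus $\re V$ has a fixed sign and $|\re V|\gtrsim\sigma$. It follows that $|\dot x|\gtrsim\sigma^{1-2\gamma/(1+\gamma)}$, and integration from $t_0$ gives $|w|\ge|x|\gtrsim\sigma^{2/(1+\gamma)}$. Since $2\gamma/(1+\gamma)<1$, we again obtain $S<\infty$.
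\end{proof}

\begin{lem}\label{lem:collapse}
Let $A,b_0>0$ and let $m\ge1$ be an integer. Assume either that $m\gamma>1$, or that $m=\gamma=1$ and $A\le b_0^2/128$. Put $\ell(t)=4A|t|^m/b_0$. Let $\tau>0$ be small in terms of $A,b_0,m,M$, and suppose that a solution with bounded $F$ satisfies, for some $t_1\in(-\tau,0]$,
\begin{equation}\label{eq:hyp}
b(t)\ge b_0,\qquad0<|a(t)|\le A|t|^m\qquad(-\tau\le t<t_1).
\end{equation}

(a) Let $t_1=0$. For each $y_0\in(0,\ell(-\tau)]$ there is a point $w_0=x_0+iy_0$ with $|x_0|\le\ell(-\tau)$ whose trajectory, starting at time $-\tau$, tends to $0$ as $t\to0$ and satisfies
\begin{equation}\label{eq:depth}
y(t)\le\ell(t)\exp\Big(-\frac{b_0}{32}\int_{-\tau}^t\ell^{-\gamma}\,dt'\Big).
\end{equation}
Moreover, for every $r>0$, every neighborhood of $w_0$ contains a set of positive measure whose trajectories exist on $[-\tau,0]$ and end in $\HH\cap B(0,r)$.

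(b) Let $m\gamma>1$ and $t_1<0$. Let $\delta>0$ be small in terms of $\tau$, with $|t_1|\le\delta^\gamma$. If a trajectory starts at time $-\tau$ in $\{y\le\ell(-\tau),\ |x|\le2\ell(-\tau)\}$ and $|w(t_1)|\le\delta$, then
\[
y(t_1)\le\exp\big(-c\,\delta^{-\gamma(m\gamma-1)}\big),
\]
where $c>0$ may also depend on $A,b_0,m$.
\end{lem}

\begin{proof}
Choose $r_1\le r_0$ so small that, for $|w|\le r_1$,
\begin{equation}\label{eq:r1}
\rho\le2|w|^\gamma,\qquad|V-a-bw|\le\frac{b_0}8|w|,\qquad
\frac B\rho\ge\frac{b_0}{2\rho}-C\log\frac{|w|}y,
\end{equation}
and $B>0$ when $y=|x|$. For small $\tau$, all trajectories under consideration remain in $\{|w|\le r_1\}$ by Lemma \ref{lem:expansion}. They exist for $t<t_1$ by Lemma \ref{lem:miss}(i). Set
\[
Q_t=\{|x|\le\ell(t),\ 0<y\le\ell(t)\},\qquad W_t=\{|x|\ge\max(\ell(t),y)\}.
\]

In $W_t$ we have $|a|\le b_0|x|/4$, $|w|\le\sqrt2|x|$ and $\rho\le4|x|^\gamma$. Hence
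\begin{equation}\label{eq:out}
\frac d{dt}|x|\ge\frac{b_0|x|}{2\rho}\ge\frac{b_0}8|x|^{1-\gamma}.
\end{equation}
Since $\ell$ decreases, and $y$ decreases when $y=|x|$, a trajectory that enters $W_t$ stays there and keeps the sign of $x$.

In $Q_t$ put $\Lambda=\log(\ell/y)\ge0$. There $\rho\le4\ell^\gamma$ and $\log(|w|/y)\le\Lambda+1$, so
\[
\dot\Lambda\ge\frac{b_0}{8\ell^\gamma}-\frac m{|t|}-C(\Lambda+1)\ge\frac{b_0}{16\ell^\gamma}-C\Lambda .
\]
The last step requires $b_0/(16\ell^\gamma)\ge m/|t|+C$. For small $\tau$ this is clear if $m\gamma>1$. If $m=\gamma=1$, it holds because $b_0/(16\ell)=b_0^2/(64A|t|)\ge2/|t|$. Thus a trajectory cannot leave $Q_t$ through the top. If $C\tau\le\log2$, it satisfies \eqref{eq:depth} as long as it stays in $Q_t$.

(a) Consider the starting points on the segment $\{y=y_0\}\cap Q_{-\tau}$. By \eqref{eq:out}, those that leave $Q_t$ to the right before time $0$ form a relatively open set containing the right endpoint. The same holds on the left, and the two sets are disjoint. By connectedness some $w_0$ belongs to neither. Its trajectory stays in $Q_t$, so it tends to $0$ and satisfies \eqref{eq:depth}.

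Let $r>0$. Continuous dependence up to a time close to $0$, followed by the Lipschitz bound for $|w|^{1+\gamma}$, shows that all trajectories starting near $w_0$ eventually stay in $B(0,r/2)$. By Lemma \ref{lem:miss} each of them converges either in $\HH$ or to $0$. Those converging to $0$ form a null set, by conservation of area and Fatou's lemma.

(b) Let $t'$ be the first time at which the trajectory lies in $W_t$, and let $t'=t_1$ if there is no such time. By \eqref{eq:out}, $t_1-t'\lesssim\delta^\gamma$, so $|t'|\lesssim\delta^\gamma$. In particular $t'>-\tau/2$, and \eqref{eq:depth} gives
\[
L(t')\ge c|t'|^{1-m\gamma}\ge c\,\delta^{-\gamma(m\gamma-1)},\qquad L=\log(1/y).
\]
By \eqref{eq:r1} we have $\dot L\ge-CL$, so $L(t_1)\ge cL(t')$.
\end{proof}

We next show that a smooth solution can realize any small Taylor polynomial of $a$.

\begin{lem}\label{lem:jets}
Let $m\ge1$. There are $b_0,\tau_0>0$, a compact set $K\subset\HH$, a neighborhood $\mathcal U$ of zero in the space of real polynomials of degree at most $m$, and a smooth family of smooth solutions $\omega^f$, $f\in\mathcal U$, such that for $|t|\le\tau_0$, uniformly in $f$,
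\[
\supp\omega^f(t)\subset K,\qquad b[\omega^f(t)]\ge2b_0,\qquad a[\omega^f(t)]=f(t)+O(|t|^{m+1}).
\]
\end{lem}

\begin{proof}
In the coordinate $w$ the equation is $\rho\,\partial_t\omega+\ol V\cdot\nabla\omega=0$. It is locally solvable for data in $C_c^\infty(\HH)$ and any smooth positive weight $\rho$. Let
\[
\mathcal J(\omega_0)=\big(a(0),a'(0),\dots,a^{(m)}(0)\big).
\]
Repeated differentiation of the equation shows that $\mathcal J$ is a polynomial in $\omega_0$. It depends continuously on finitely many derivatives of $\rho$ on $\supp\omega_0$.

First take $\rho=|w|^\gamma$. Choose a nonzero $\omega_*\in C_c^\infty(\HH)$ that is odd in $x$ and nonnegative for $x>0$, so that $b_*=b[\omega_*]>0$. The solution $\omega_*(t)$ is odd, hence $\mathcal J(\omega_*)=0$. We claim that $d\mathcal J(\omega_*)$ is onto $\R^{m+1}$.

Let $\varphi\in C_c^\infty(\HH)$ be supported away from $\supp\omega_*$. The linearized solution with datum $\varphi$ is $\varphi(t)+\vartheta(t)$, where $\varphi(t)$ is transported by the flow of $\omega_*$, $\vartheta(0)=0$, and
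\[
\rho\,\partial_t\vartheta+\ol{V[\omega_*]}\cdot\nabla\vartheta+\ol{V[\vartheta]}\cdot\nabla\omega_*=-\ol{V[\varphi(t)]}\cdot\nabla\omega_* .
\]
Thus $\partial_t^j\vartheta(0)$ is supported in $\supp\omega_*$. It is a fixed linear expression in the time derivatives of $V[\varphi(t)]$ of order less than $j$, restricted to a neighborhood of that support. Now let $\varphi\rho$ tend to the unit mass at $iy$, with $y$ small. By symmetry this point moves on the imaginary axis, according to
\[
\dot y=-y^{1-\gamma}B(iy,t),
\]
where $B(iy,t)$ is smooth up to $y=0$ and $B(0,0)=b_*$. In the limit,
\[
a[\varphi(t)]=\frac1{\pi y(t)},\qquad V[\varphi(t)](w)=\frac{y(t)}{\pi(w^2+y(t)^2)}.
\]
Each time derivative costs at most a factor $y^{-\gamma}$, so $a[\partial_t^j\vartheta(0)]=O(y^{-j\gamma})$. The range of $d\mathcal J(\omega_*)$, being closed, therefore contains for each small $y$ a vector with components
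\[
(c_j+o(1))\,y^{-1-j\gamma},\qquad c_j=\frac{b_*^j}\pi\prod_{i=0}^{j-1}(1+i\gamma)>0,\qquad 0\le j\le m.
\]
These have distinct orders of growth as $y\to0$, so they satisfy no linear relation. This proves the claim.

Choose an $(m+1)$-dimensional space $X\subset C_c^\infty(\HH)$ on which $d\mathcal J(\omega_*)$ is invertible. Now let $\rho$ be the weight of $\Omega$. By Lemma \ref{lem:rho}(a), $\rho_\ve(w)=\ve^{-\gamma}\rho(\ve w)$ tends to $|w|^\gamma$ in $C^\infty_{\rm loc}(\HH)$. The corresponding maps $\mathcal J_\ve$ thus converge to $\mathcal J$ in $C^1$ near $\omega_*$ in $\omega_*+X$. For a fixed small $\ve$, the inverse function theorem gives a smooth inverse of $\mathcal J_\ve$ on a neighborhood of $0$, with values so close to $\omega_*$ that $b\ge b_*/2$. Finally, if $\omega(w,t)$ is a solution for $\rho_\ve$, then $\omega(w/\ve,t)$ is one for $\rho$, with $a$ and $b$ multiplied by $\ve^{1+\gamma}$ and $\ve^\gamma$.
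\end{proof}

The last lemma gives regularity of $a$ in time without any bound on $\nabla\omega$. It is a quantitative variant of the time regularity of Euler trajectories found by Chemin \cite{C} and Gamblin \cite{G}.

\begin{lem}\label{lem:analytic}
Let $K\subset\HH$ be compact, let $N\ge1$, and let $\delta>0$ be small in terms of $K,N,M$. Let $\omega$ be a smooth compactly supported solution on $[t_1,t_2)$ such that
\[
\supp\omega(t_1)\subset K\cup\{|w|\le r_0/2\},\qquad|\mu(t_1)|(B(0,\delta))\le\delta^{2N+6}.
\]
Then there is a function $\hat a$, holomorphic for $|t-t_1|<\delta^5$ and real for real $t$, such that $|\hat a|\le C/\delta$ and $|a(t)-\hat a(t)|\le\delta^N$ for $t_1\le t<\min(t_2,t_1+\delta^5)$.
\end{lem}

\begin{proof}
Let $\mathcal R(x,y)=(x,-y)$, $E_0=\supp\omega(t_1)\setminus B(0,\delta)$ and $E=E_0\cup\mathcal RE_0$. Let $\mu_1$ be the odd extension to $E$ of $\mu(t_1)|_{E_0}$. The field $\ol V$ is the convolution of the odd extension of $\mu$ with $\mathcal K_0$, where
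\[
\mathcal K_r(z)=\frac{(-z_2,z_1)}{2\pi(z_1^2+z_2^2+r^2)} .
\]
Put $r=\delta^{N+3}$ and consider, for $\alpha\in E$,
\begin{equation}\label{eq:model}
\dot Z(\alpha)=\frac1{\rho(Z(\alpha))}\int_E\mathcal K_r\big(Z(\alpha)-Z(\alpha')\big)\,d\mu_1(\alpha'),\qquad Z(\alpha,t_1)=\alpha .
\end{equation}
We view this as an equation for $Y=Z-\mathrm{id}$ in the Banach space of Lipschitz maps $E\to\C^2$ commuting with $\mathcal R$, in the ball $\|Y\|_\infty+\mathrm{Lip}(Y)<c\delta$.

By Lemma \ref{lem:rho}(a), the even extension of $1/\rho$ is holomorphic in a $2c\delta$-neighborhood of $E$ in $\C^2$. There it is $O(\delta^{-2})$, with gradient $O(\delta^{-3})$. If $z_0\in\R^2$ and $z\in\C^2$ satisfy $|z-z_0|\le|z_0|/10$, then
\[
|\mathcal K_r(z)|\lesssim(|z_0|+r)^{-1},\qquad|\nabla\mathcal K_r(z)|\lesssim(|z_0|+r)^{-2}.
\]
As $\mu_1$ has bounded density, the integral in \eqref{eq:model} is bounded. Its Lipschitz constant in $\alpha$ is $O(\log(1/r))$: for two points at distance $d$, use the first bound where $|\alpha-\alpha'|\le100d$ and the second elsewhere. So the right side of \eqref{eq:model} is a holomorphic map on the ball, of norm $O(\delta^{-3}\log(1/r))$. Picard iteration gives a holomorphic solution for $|t-t_1|<c\delta^4/\log(1/r)$, and this radius exceeds $\delta^5$. Put
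\[
\hat a(t)=\int_{E_0}P(Z(\alpha,t))\,d\mu_1(\alpha).
\]
This function is holomorphic, real for real $t$, and $O(1/\delta)$.

Let $X$ be the true flow on $E_0$, extended to $E$ by reflection, and let $D(t)=\sup_E|X-Z|$ for real $t$. During the time considered, $X$ moves points by $O(\delta^3)$. The vorticity starting in $B(0,\delta)$ has bounded density and mass at most $r^2$. Splitting the integrals at distance $r$ from the singularity, we see that it contributes $O(r)$ to $V$ and to $a$ at all these times. Replacing $\mathcal K_0$ by $\mathcal K_r$ also changes $V$ by $O(r)$. Both $X$ and $Z$ push $|\mu_1|$ forward to measures of bounded density. Splitting at $|Z(\alpha)-Z(\alpha')|=4D+r$ therefore gives
\[
\int_E\big|\mathcal K_r(X(\alpha)-X(\alpha'))-\mathcal K_r(Z(\alpha)-Z(\alpha'))\big|\,d|\mu_1|(\alpha')\lesssim(D+r)\log(1/r).
\]
Hence $\dot D\lesssim\delta^{-3}\log(1/r)(D+r)$, and $D\le r$ for $t-t_1<\delta^5$. It follows that $|a-\hat a|\lesssim\delta^{-2}r=\delta^{N+1}$.
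\end{proof}

\section{Proof of Theorems \ref{thm:convex}, \ref{thm:blowup} and \ref{thm:stable}}

\begin{proof}[Proof of Theorem \ref{thm:convex}]
By Lemma \ref{lem:convex}(a), no trajectory approaches $\partial\Omega$ in finite time, forward or backward. So the flow maps $\Phi_{s,t}$ from time $s$ to time $t$ are homeomorphisms of $\Omega$, continuous in $(s,t,z)$, and $\omega(t)=\omega_0\circ\Phi_{t,0}$ by (S2).

Fix $T>0$ and $p\in\partial\Omega$. We claim that
\begin{equation}\label{eq:equi}
\sup_{0\le s,t\le T}\operatorname{diam}\Phi_{s,t}\big(\Omega\cap B(p,d)\big)\to0\qquad\text{as }d\to0 .
\end{equation}
Let $\Sigma$ be the set of boundary points with $\theta\le\pi/2$; it has at most four elements. For $p\in\Sigma$ the claim follows from Lemma \ref{lem:convex}(b). If $p\notin\Sigma$, the same estimate shows that trajectories starting near $p$ avoid a fixed neighborhood of $\Sigma$ during $[0,T]$. Cover the boundary outside a smaller neighborhood of $\Sigma$ by finitely many of the sets $\{|w|<r_0/4\}$, centered at points with $\theta>\pi/2$. The corresponding conformal maps and their inverses are locally H\"older continuous, because $\Omega$ is a Lipschitz domain. By Lemma \ref{lem:convex}(c) there are thus $\tau,C>0$ and $c\in(0,1)$ with the following property. Two of our trajectories that are within $d$ of each other and of $\partial\Omega$ remain within $Cd^c$ of each other and of $\partial\Omega$ for a time $\tau$. After $n$ steps the bound is at most $C^{1/(1-c)}d^{c^n}$, which proves \eqref{eq:equi}.

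By \eqref{eq:equi}, $\Phi_{s,t}$ extends to $\ol\Omega$, continuously in $(s,t,z)$. The extensions of $\Phi_{s,t}$ and $\Phi_{t,s}$ are inverse to each other. This proves the first two assertions. If $\Sigma$ is empty, one cover serves for all $p$ and $T$, and the bound after $n$ steps gives \eqref{eq:holder} when $\|\omega_0\|_\infty=1$. The general case follows by rescaling time.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:blowup}]
We shift time so that the solution starts at $-\tau$ and blows up at $0$. Choose $m$ with $m\gamma>1+n$, and apply Lemma \ref{lem:jets}. Fix $A>0$ such that $\frac A2(-t)^m$ lies in the interior of $\mathcal U$. We choose $\tau$, then $\sigma_0\ll\tau$, and finally $\ve\in(0,1]$, all small. On $\R^{m+1}$ we use the maximum norm.

\smallskip
\emph{Step 1: a family of solutions.} Let $\ell_0=\ell(-\tau)$, with $\ell$ as in Lemma \ref{lem:collapse}. Choose $\varphi\in C_c^\infty(\{0<y<\ell_0,\ |x|<2\ell_0\})$ with $0\le\varphi\le1$, equal to $1$ near the segment $\{y=\ell_0/2,\ |x|\le\ell_0\}$ and to $0$ near $\{y=\ell_0/4\}$. For $\lambda\in[-1,1]^{m+1}$ put
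\[
f_\lambda(t)=\frac A2(-t)^m+\sigma_0^{m+1/2}\sum_{j=0}^m\lambda_j(t/\sigma_0)^j .
\]
This polynomial lies in $\mathcal U$ if $\sigma_0$ is small. Let $\omega_\lambda$ be the smooth solution with
\[
\omega_\lambda(-\tau)=\omega^{f_\lambda}(-\tau)+\ve\varphi,
\]
and write $a_\lambda(t)=a[\omega_\lambda(t)]$.

For small $\tau$ the following statements hold for $t\le0$, as long as $\omega_\lambda$ exists, uniformly in $\lambda$, $\sigma_0$ and $\ve$. The particles from $K$ remain in a fixed compact set $K'\subset\HH$. Those from $\supp\varphi$ remain in $\{|w|\le r_0/2\}$. We have $b\ge b_0$, by (S1) and because $b[\varphi]=O(\ell_0^\gamma)$. By (S3) and Lemma \ref{lem:miss}(i), the smooth solution continues as long as $a_\lambda$ stays away from zero.

Let $\sigma_k=2^{-k}\sigma_0$. Our aim is to find $\lambda$ for which
\begin{equation}\label{eq:tube}
\frac A4|t|^m\le a_\lambda(t)\le A|t|^m
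\end{equation}
on all of $[-\tau,0)$. Interpolate $a_\lambda-\frac A2(-t)^m$ at $m+1$ equally spaced points of $[-\sigma_k,-\sigma_{k+1}]$, and write the interpolating polynomial as
\[
\sigma_k^{m+1/2}\sum_{j=0}^mc_{k,j}(t/\sigma_k)^j,\qquad c_k=c_k(\lambda)\in\R^{m+1}.
\]
If $a_\lambda$ were a polynomial of degree at most $m$, we would have $c_{k+1}=\mathcal Dc_k$, where $\mathcal D=\operatorname{diag}(2^{m+1/2-j})$. Note that $\|\mathcal D^{-1}\|\le2^{-1/2}$.

For $\ve=0$, Lemma \ref{lem:jets} gives $c_0(\lambda)=\lambda+O(\sigma_0^{1/2})$ and
\[
\Big|a_\lambda(t)-\frac A2|t|^m\Big|\lesssim(\tau+\sigma_0^{1/2})|t|^m\qquad\text{on }[-\tau,-\sigma_1].
\]
The vorticity issuing from $\ve\varphi$ contributes $O(\ve)$ to $a$ and to the velocity on $K'$. By the interior stability of the flow, $a_\lambda$ converges to its value for $\ve=0$ as $\ve\to0$, uniformly in $\lambda$ and on the interval of existence. For small $\ve$, therefore, every $\omega_\lambda$ exists and satisfies \eqref{eq:tube} on $[-\tau,-\sigma_1]$, the map $c_0$ is continuous, and
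\begin{equation}\label{eq:c0}
|c_0(\lambda)-\lambda|\le\tfrac12 .
\end{equation}

\smallskip
\emph{Step 2: from one scale to the next.} Suppose that \eqref{eq:tube} holds on $[-\tau,-\sigma_{k+1}]$ and that $|c_k|\le1$. We claim that $\omega_\lambda$ exists and satisfies \eqref{eq:tube} on $[-\tau,-\sigma_{k+2}]$, and that
\begin{equation}\label{eq:step}
|c_{k+1}-\mathcal Dc_k|\le C\sigma_k^{1/4},
\end{equation}
with $C$ independent of $k,\lambda,\sigma_0$ and $\ve$.

Put $t_1=-\sigma_k$, $\iota=1/(20m+24)$, $\delta=\sigma_k^\iota$ and $N=(m+1)/\iota$. The vorticity in $B(0,\delta)$ at time $t_1$ comes from $\supp\varphi$. By Lemma \ref{lem:collapse}(b) it lies below the height $\exp(-c\delta^{-\gamma(m\gamma-1)})$, so its mass is at most $\delta^{2N+6}$ if $\sigma_0$ is small. Apply Lemma \ref{lem:analytic}, and let $f$ be the Taylor polynomial of $\hat a$ of degree $m$ at $t_1$. Cauchy's estimates give
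\begin{equation}\label{eq:poly}
|a_\lambda(t)-f(t)|\lesssim\delta^{-1}(\sigma_k/\delta^5)^{m+1}+\delta^N\lesssim\sigma_k^{m+3/4}
\end{equation}
for all $t\in[-\sigma_k,0]$ at which $\omega_\lambda$ exists. So the normalized coefficients of $f-\frac A2(-t)^m$ at the scale $\sigma_k$ are $c_k+O(\sigma_k^{1/4})$. In particular, $|a_\lambda-\frac A2|t|^m|\lesssim\sigma_k^{m+1/2}$ at the same times. For small $\sigma_0$ this implies \eqref{eq:tube} up to $-\sigma_{k+2}$, and so the solution continues to that time. Interpolating \eqref{eq:poly} on $[-\sigma_{k+1},-\sigma_{k+2}]$ now gives \eqref{eq:step}.

\smallskip
\emph{Step 3: the choice of $\lambda$.} Let $G_0=\{\lambda:|c_0|\le1\}$. Inductively, by Step 2 and (S3), $c_{k+1}$ is defined and continuous on $G_k$, and $G_{k+1}=G_k\cap\{|c_{k+1}|\le1\}$ is closed. By Tietze's theorem, extend $c_{k+1}-\mathcal Dc_k$ from $G_k$ to a continuous map $e_k$ on $[-1,1]^{m+1}$ with $|e_k|\le C\sigma_k^{1/4}$. (Take $e_k=0$ if $G_k$ is empty.) Put
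\[
\hat c_k=-\sum_{i\ge k}\mathcal D^{\,k-1-i}e_i .
\]
These maps are continuous, $\hat c_{k+1}=\mathcal D\hat c_k+e_k$, and $|\hat c_k|\le\frac12$ if $\sigma_0$ is small. By \eqref{eq:c0} and Brouwer's theorem, the map $\lambda\mapsto\lambda-c_0(\lambda)+\hat c_0(\lambda)$ has a fixed point in the cube. At this point $c_0=\hat c_0$, and by induction $\lambda\in G_k$ and $c_k=\hat c_k$ for all $k$. Hence $\omega_\lambda$ is smooth and compactly supported on $[-\tau,0)$, and satisfies \eqref{eq:tube} there.

\smallskip
\emph{Step 4: blow-up.} Apply Lemma \ref{lem:collapse}(a) with $y_0=\ell_0/2$ and with $y_0=\ell_0/4$. The initial vorticity equals $\ve$ near the first point $w_0$ and $0$ near the second. So $\omega_\lambda(\cdot,0)$ takes each of these values on a set of positive measure in every neighborhood of $p$. Thus the solution blows up at $p$.

For $t<0$ the vorticity vanishes near $\partial\Omega$ and equals $\ve$ on the first trajectory. The distance of this trajectory from $\partial\Omega$ is $O(y(t))$, since $g'$ is bounded near $0$. By \eqref{eq:depth},
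\[
\|\nabla\omega_\lambda(t)\|_\infty\ge\frac{c\ve}{y(t)}\ge c\ve\exp\big(c|t|^{1-m\gamma}\big)
\]
for $t$ near $0$. As $m\gamma-1>n$, the proof is complete.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:stable}]
(a) Here $\gamma\ge1$. Apply Lemma \ref{lem:jets} with $m=1$. Fix $0<A\le b_0^2/(128\max(n,1))$ so small that $f_\tau(t)=A(\tau-t)/2$ lies in $\mathcal U$ for all small $\tau\ge0$. The state $\omega^\circ=\omega^{f_0}(0)$ has $a=0$ and $b\ge2b_0$, and $q[\omega^\circ]=-A/2$ by \eqref{eq:aevol}.

Put $\ell_0=4A\tau/b_0$. Choose $\varphi\in C_c^\infty(\HH\cap B(0,3\ell_0))$ with $0\le\varphi\le1$, equal to $1$ near the segment $\{y=\ell_0/2,\ |x|\le2\ell_0\}$ and to $0$ near $\{y=\ell_0/4\}$. Let
\[
\omega^\sharp=\omega^{f_\tau}(0)+\varphi,\qquad\ve=\tau^2,\qquad T_0=2\tau .
\]
Consider any solution on $[0,2\tau]$ with $\|\omega_0-\omega^\sharp\|_\infty+\|F\|_\infty\le\ve$. The error terms below are uniform over all such solutions as $\tau\to0$.

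By (S1), $\omega(t)\to\omega^\circ$ in $H^{-1}$, uniformly for $0\le t\le2\tau$. Hence $b(t)\ge b_0$ and $q(t)=-A/2+o(1)$ on this interval. Also $a(0)=A\tau/2+O(\tau^2)$, since $a[\varphi]=O(\tau^{1+\gamma})$. Lemma \ref{lem:a} with $s=0$ gives
\[
a(t)=A(\tau-t)/2+o(\tau)\qquad(0\le t\le2\tau).
\]
So $a$ has a first zero $T=\tau+o(\tau)$. The same lemma with $s=T$ gives
\[
a(t)=\big(A/2+o(1)\big)(T-t)\qquad(0\le t\le T).
\]
For small $\tau$, Lemma \ref{lem:collapse}(a) therefore applies on $[0,T]$, after a shift of time. Its initial box has half-width $(1+o(1))\ell_0$, so we may use $y_0=\ell_0/2$ and $y_0=\ell_0/4$. By (S2), in every neighborhood of $p$ the function $\omega(\cdot,T)$ is at least $3/4$ on one set of positive measure and at most $1/4$ on another. Thus the blow-up is stable.

Now let $F=0$, and let $\omega_0$ be smooth and supported near $\supp\omega^\sharp$. The particles starting near $K$ stay in a compact subset of $\Omega$ for $t\le2\tau$. Those starting near $\supp\varphi$ stay in $\{|w|\le r_0\}$ and, by Lemma \ref{lem:miss}(i), do not reach the boundary before $T$. By (S3) the solution is unique and smooth on $[0,T)$. As in Step 4 above, $\|\nabla\omega(t)\|_\infty\ge c/y(t)$ along the first trajectory. The exponent in \eqref{eq:depth} has absolute value
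\[
\frac{b_0}{32}\Big(\frac{b_0}{4A}\Big)^\gamma\int_0^t(T-t')^{-\gamma}\,dt' .
\]
Since $\gamma-1=(2\theta-3\pi)/\pi$ and $b_0^2/(128A)\ge n$, this gives \eqref{eq:rate}.

\smallskip
(b) Let $a_j$ and $q_j$ be the functionals associated with the reentrant corners $p_1,\dots,p_J$. The kernel of $a_j$, as a function on $\Omega$, is unbounded at $p_j$ and only there. So the $a_j$ are linearly independent on $C_c^\infty(\Omega)$, and we may choose $\varphi_i$ with $a_j[\varphi_i]=\delta_{ij}$.

On $[k,k+1)$, $k=0,1,\dots$, we shall take $|h_j|=\ve_k=\ve e^{-k-1}$. Then $\|\omega\|_\infty$ and $\|F\|_\infty$ have a bound $M$ that is independent of time and of the signs of the $h_j$. By (S1) and Lemma \ref{lem:a}, we can divide $[k,k+1]$ in advance into finitely many intervals on each of which every $q_j$ oscillates by at most $\ve_k/2$. We treat these intervals in order.

Suppose that the solution is smooth and compactly supported up to the left endpoint of such an interval $[s,s']$. On $[s,s')$ set $h_j=\ve_k$ if $q_j(s)\ge0$, and $h_j=-\ve_k$ otherwise. Then $q_j+a_j[F]=q_j+h_j$ has a fixed sign and absolute value at least $\ve_k/2$, as long as the smooth solution exists.

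Assume that it ceases to exist at some $t_0\in(s,s']$. By (S3), a trajectory accumulates at a boundary point as $t\to t_0$. By Lemma \ref{lem:convex}(a) this point is some $p_j$, and by Lemma \ref{lem:expansion} the trajectory converges to it. Lemma \ref{lem:miss}(i) gives $a_j(t_0)=0$. Then \eqref{eq:aevol} shows that
\[
\frac{\ve_k}4(t_0-t)\le|a_j(t)|\le C(t_0-t)
\]
for $t<t_0$ close to $t_0$. The angle at $p_j$ is less than $3\pi/2$, so $\gamma<1$, and this contradicts Lemma \ref{lem:miss}(ii). The solution therefore remains smooth and compactly supported through $s'$, and by induction for all time. It is unique by (S3).
\end{proof}

\end{document}
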